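\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sys}{\mathrm{sys}}

\begin{document}

\title{Symplectic capacities of disc cotangent bundles\\ of Finsler tori and projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that, up to an arbitrarily small rescaling, the unit disc cotangent bundle of every Finsler two-torus symplectically contains that of its flat stable norm, and that of every reversible Finsler projective plane contains that of the round metric with the same systole. Hence, for all reversible metrics on these surfaces, every normalized capacity is at least twice the systole. We deduce the strong Viterbo conjecture for convex bodies in $\R^4$ that are invariant under the quaternion group.
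\end{abstract}

\section{Introduction}
A normalized symplectic capacity assigns a number $c(M,\omega)\in[0,\infty]$ to every symplectic manifold of a fixed dimension $2n$, subject to three rules.
\begin{description}
\item[Embedding] The value does not decrease along symplectic embeddings.
\item[Scaling] Multiplying $\omega$ by $r>0$ multiplies the value by $r$.
\item[Normalization] The ball $B(a)=\{\pi|z|^2<a\}$ and the cylinder $Z(a)=\{\pi|z_1|^2<a\}$ in $\C^n$ both have capacity $a$.
\end{description}
Such functions exist by the non-squeezing theorem \cite{Gromov}. The smallest one is the Gromov width $c_G$, defined by embedding balls into $M$. The largest one is the cylindrical capacity $c_Z$, defined by embedding $M$ into cylinders.

Two classes of examples have guided the study of capacities. The first consists of convex bodies in $\C^n$, on which the strong Viterbo conjecture predicted that $c_G=c_Z$. Haim-Kislev and Ostrover disproved this with a body in $\R^4$ that is not centrally symmetric \cite{HO}, and it is now natural to ask which symmetries restore the conjecture. In dimension four it holds for toric and circle-invariant convex domains \cite{GHR,MRV} and for domains $C^3$-close to the ball \cite{Edt}.

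The second class consists of the disc cotangent bundles
\[
D^*_FQ=\{(q,p)\in T^*Q\mid F^*(q,p)<1\},\qquad \omega_{\mathrm{can}}=\dd p\wedge\dd q .
\]
Here $Q$ is a closed manifold and $F^*$ is dual to a Finsler metric $F$. We assume that $F$ is smooth off the zero section and that $F^2$ has positive definite fibre Hessian there. The metric is reversible if $F(q,-v)=F(q,v)$. Its systole $\sys(F)$ is the least length of a non-contractible loop. We write $\lambda D^*_FQ=\{F^*<\lambda\}$.

The Gromov width is known for the round $S^2$ and $\RP^2$ \cite{FR} and for spheres of revolution \cite{FRV}. Benedetti, Bimmermann and Zehmisch \cite{BBZ} proved that every normalized capacity equals $2\,\sys(F)$ for flat Riemannian tori, and that the Hofer--Zehnder capacity has this value for flat reversible Finsler tori; see also \cite{ZZ}. Together with \cite{OAI}, their argument gives this value for all normalized capacities of flat reversible Finsler tori. In each of these examples the geodesic flow is integrable. Our aim is to treat arbitrary metrics on $\T^2=\R^2/\Z^2$ and on $\RP^2$.

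Given a Finsler metric on $\T^2$, let $d(x,y)$ be the least length of a path from $x$ to $y$ in $\R^2$. The stable norm and its open dual unit ball are
\[
\|v\|=\lim_{t\to\infty}\frac{d(0,tv)}{t},\qquad K^*=\{\xi\in(\R^2)^*\mid \xi\cdot v<\|v\|\text{ for all }v\neq0\}.
\]
Thus $\T^2\times K^*$ is the disc cotangent bundle of a flat, possibly non-smooth, norm. Our main theorem says that the flat and round models are symplectically the smallest possible.

\begin{theorem}\label{thm:emb}
Let $0<\lambda<1$.
\begin{enumerate}
\item For every Finsler metric $F$ on $\T^2$, reversible or not, there is a symplectic embedding
\[
\T^2\times\lambda K^*\hookrightarrow D^*_F\T^2 .
\]
\item Let $F$ be a reversible Finsler metric on $\RP^2$, and let $g$ be the round metric with $\sys(g)=\sys(F)$. Then there is a symplectic embedding
\[
\lambda D^*_g\RP^2\hookrightarrow D^*_F\RP^2 .
\]
\end{enumerate}
\end{theorem}

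No pointwise comparison between the metrics is assumed. As a first consequence, the lower bound of \cite{BBZ} holds in dimension two without flatness.

\begin{theorem}\label{thm:cap}
If $F$ is a reversible Finsler metric on $Q=\T^2$ or $Q=\RP^2$ and $c$ is a normalized capacity, then
\[
c(D^*_FQ,\omega_{\mathrm{can}})\geq 2\,\sys(F).
\]
If $Q=\T^2$ is smoothly fibred by circles of length at most $L$, then $c(D^*_F\T^2,\omega_{\mathrm{can}})\leq 2L$. In particular, all normalized capacities equal $2\,\sys(F)$ if the fibres have length $\sys(F)$.
\end{theorem}

\begin{Remark}
Taking volumes recovers three known sharp inequalities. Part 1 of Theorem \ref{thm:emb} gives the theorem of Burago and Ivanov \cite{BI} that a Finsler two-torus has at least the Holmes--Thompson area of its stable norm. Part 2 gives Pu's inequality \cite{Pu} in the Finsler form due to Ivanov \cite{Iv}. Theorem \ref{thm:cap} gives Sabourau's systolic inequality for reversible Finsler tori \cite{Sab}. So each of these inequalities is the volume constraint of a symplectic embedding.
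\end{Remark}

The second consequence concerns convex bodies. Identify $\R^4$ with the quaternions $\HH$, with symplectic form $\langle i\,\cdot,\cdot\rangle$. The quaternion group $\{\pm1,\pm i,\pm j,\pm k\}$ acts by left multiplication. The passage from invariant bodies to Finsler metrics, and the use of Pu's inequality to study Viterbo's conjecture, are due to Chaidez and Tanny \cite{CT}. They ask whether the Gromov width of such a body equals its Ekeland--Hofer--Zehnder capacity \cite[Question 26]{CT}. The answer is yes.

\begin{theorem}\label{thm:vit}
All normalized capacities coincide on convex bodies in $\HH$ that are invariant under the quaternion group.
\end{theorem}

For example, this applies to every convex body in $\R^4$ that is invariant under signed permutations of the coordinates.

The proof of Theorem \ref{thm:emb} starts from an observation of \cite{BI,Iv}: on a surface, the differentials of a circle of distance-like functions are cyclically ordered. Related ordered families for twist maps appear in \cite{Ban,AZ}. We average such a family against the Poisson kernel, in the spirit of the use of Busemann functions in \cite{BCG}. The Rad\'o--Kneser--Choquet theorem then shows that the average is the generating function of a symplectic embedding.

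The method is two-dimensional. It does not settle the strong Viterbo conjecture for general centrally symmetric bodies in $\R^4$, and we prove nothing for surfaces of negative Euler characteristic. For those surfaces it would be interesting to know whether an inequality between marked length spectra forces an embedding of the hyperbolic disc bundle.

\section{Proof of Theorem \ref{thm:emb}}
\subsection{Harmonic averages}
Let $\D$ be the open unit disc and $\D_r$ the closed disc of radius $r<1$. Let $P[\varphi]$ denote the Poisson integral of a bounded measurable map $\varphi$ on $S^1=\partial\D$.

A real function $\varphi$ on $S^1$ is \emph{unimodal} if the sets $\{\varphi>m\}$ and $\{\varphi\geq m\}$ are connected for all $m$. A map from $S^1$ to a Jordan curve is \emph{monotone} if it is injective and preserves the cyclic order for one of the two orientations. A monotone map has one-sided limits everywhere and is continuous off a countable set.

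The following lemma is a form of the Rad\'o--Kneser--Choquet theorem, see \cite[Chapter 3]{Dur}. We include the proof.

\begin{lemma}\label{lem:rkc}
\begin{enumerate}
\item If $\varphi$ is bounded, unimodal and not almost everywhere constant, then $P[\varphi]$ has no critical point.
\item Let $\varphi$ be a monotone map to the boundary of a planar convex body. Let $C$ be the interior of the convex hull of its one-sided limits. If $C\neq\emptyset$, then $P[\varphi]$ is a diffeomorphism from $\D$ onto $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. By M\"obius invariance it is enough to consider the origin. Let $m$ be a median of $\varphi$. There is a half circle, with midpoint $e^{i\theta_0}$, on which $\varphi\geq m$ and off which $\varphi\leq m$, almost everywhere. The derivative of $P[\varphi]$ at $0$ in the direction $e^{i\theta_0}$ is
\[
\frac1\pi\int_0^{2\pi}\cos(\theta-\theta_0)\big(\varphi(e^{i\theta})-m\big)\,\dd\theta>0 .
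\]

2. Part 1 applies to $l\circ\varphi$ for every linear functional $l\neq0$. Hence $P[\varphi]$ is a local diffeomorphism, and its image lies in $C$. As $\zeta\to s\in S^1$, the values $P[\varphi](\zeta)$ accumulate only on the segment between the two one-sided limits of $\varphi$ at $s$. By monotonicity this segment lies in $\partial C$. So $P[\varphi]\colon\D\to C$ is proper. It is therefore a covering of a convex set, and hence a diffeomorphism.
\end{proof}

Let $\Omega$ be the interior of a closed disc $\overline\Omega$ with boundary $S^1$, and let $F$ be a Finsler metric on $\Omega$. We allow $\Omega=\R^2$, compactified by the circle of directions. For a unit vector $v$, let $p(v)$ be the unique covector of dual norm one that takes the value one on $v$. In each fibre, $v\mapsto p(v)$ is a homeomorphism between the two unit circles.

A function $u\colon\Omega\to\R$ is \emph{dominated} if its increase along every path is at most the length of the path. A path is \emph{calibrated} if equality holds. Calibrated paths are minimizing.

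Let $(u_s)_{s\in S^1}$ be a family of dominated functions such that $s\mapsto u_s(x)$ is bounded and Borel for each $x$. Let $A_s(x)$ be the set of unit vectors at $x$ whose maximal backward geodesic in $\Omega$ is calibrated for $u_s$. We call the family a \emph{fan} if every $A_s(x)$ is non-empty and all these backward geodesics converge to $s$ in $\overline\Omega$.

\begin{proposition}\label{prop:fan}
Let $(u_s)$ be a fan. Choose covectors $p_s(x)\in p(A_s(x))$ and set
\[
U(x,\zeta)=P[s\mapsto u_s(x)](\zeta).
\]
\begin{enumerate}
\item For each $x$, the map $s\mapsto p_s(x)$ is monotone. For all but countably many $s$, the function $u_s$ is differentiable at $x$ with differential $p_s(x)$.
\item The function $U$ and all its $\zeta$-derivatives are of class $C^1$.
\item For each $x$, the map $\zeta\mapsto\dd_xU(x,\zeta)$ is a diffeomorphism from $\D$ onto an open convex set $C(x)\subset\{F^*(x,\cdot)<1\}$. This set is the interior of the convex hull of the one-sided limits of $s\mapsto p_s(x)$. In particular, the mixed Hessian $\partial_\zeta\partial_xU$ is invertible.
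\end{enumerate}
\end{proposition}

\begin{proof}
Fix $x$. For $s\neq s'$ the sets $A_s(x)$ and $A_{s'}(x)$ are disjoint, because the corresponding backward geodesics have different limits.

Two such geodesics meet only at $x$. Suppose they meet at $y\neq x$. Follow the first from a point shortly before $y$ up to $y$, and then the second from $y$ to $x$. This path is minimizing, so it has no corner, and the two geodesics coincide. This is a contradiction.

Thus three such geodesics form an embedded tripod with ends on $S^1$, and their cyclic order at $x$ is that of their ends. Hence every selection $s\mapsto v_s\in A_s(x)$ is monotone. Changing a selection at a single parameter gives another monotone map. So $A_s(x)$ is a single vector at every continuity point of a selection, that is, for all but countably many $s$.

For fixed $s$, the sets $A_s(y)$ have closed graph, by continuity of $u_s$ and of the geodesic flow. If $u_s$ is differentiable at $y$ and $v\in A_s(y)$, then $\dd u_s(y)$ has dual norm at most one and value one on $v$. So it equals $p(v)$. Consequently, if $A_s(x)$ is a single vector, then $p_s(y)\to p_s(x)$ as $y\to x$, and the locally Lipschitz function $u_s$ is differentiable at $x$. This proves 1.

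By dominated convergence, $P[s\mapsto p_s(x)](\zeta)$ and all its $\zeta$-derivatives are continuous in $(x,\zeta)$. By the theorems of Rademacher and Fubini, this integral is the distributional derivative $\dd_xU$. This proves 2.

The dual unit circle is strictly convex, so $C(x)\neq\emptyset$. Now 3 follows from Lemma \ref{lem:rkc}.
\end{proof}

\begin{Remark}\label{rem:smooth}
The set $M=\{(x,p)\mid p\in C(x)\}$ is open in $T^*\Omega$, since it is the image of the continuous injection $(x,\zeta)\mapsto(x,\dd_xU)$. Let $Y\subset\Omega$ be compact, and let $\mathcal A\subset M$ be a compact set lying over $Y$. Choose $r<1$ such that $\mathcal A$ lies in the image of $Y\times\operatorname{int}\D_r$.

Mollifying in $x$ approximates $U$, $\dd_xU$ and their $\zeta$-derivatives uniformly on $Y\times\D_r$. So we may replace $U$ by a smooth function while keeping the following open conditions on $Y\times\D_r$:
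\begin{itemize}
\item the mixed Hessian is invertible;
\item the map $(x,\zeta)\mapsto(x,\dd_xU)$ is an embedding into $\{F^*<1\}$, and its image contains $\mathcal A$.
\end{itemize}
Using a cut-off function in $x$, we may leave $U$ unchanged over any closed set near which it is already smooth.
\end{Remark}

\subsection{The torus}\label{sec:torus}
We first recall some classical properties of the stable norm \cite{Hed,Ban}, with proofs that do not use reversibility. For $k\in\Z^2\setminus\{0\}$, let $\ell(k)$ be the least length of a loop in the class $k$.

Let $m$ be a positive integer. A generic loop that winds $m$ times around the cylinder $\R^2/\Z k$ splits into simple loops with winding numbers $0$ or $\pm1$. At least $m$ of them have winding number $1$. Hence $\ell(mk)=m\ell(k)$. Moreover $d(0,k)-\ell(k)$ is bounded. It follows that
\begin{equation}\label{eq:stable}
\|k\|=\ell(k),\qquad d(y,x)=\|x-y\|+O(1)
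\end{equation}
uniformly in $x$ and $y$.

The stable norm is strictly convex. Otherwise it would be additive on an open cone, and this cone would contain independent lattice vectors $k$ and $k'$. Shortest loops in these classes meet, and they do so with different velocities. Their concatenation has a corner, so $\ell(k+k')<\ell(k)+\ell(k')$. This contradicts additivity.

For each direction $s\in S^1$, choose $\xi_s\in\partial K^*$ with $\xi_s\cdot(-s)=\|{-s}\|$. By strict convexity, the positive multiples of $-s$ are the only non-zero vectors $v$ with $\xi_s\cdot v=\|v\|$. In particular $s\mapsto\xi_s$ is monotone. Its one-sided limits have convex hull $\overline{K^*}$, since they attain the maximum of every linear functional. Define
\[
u_s(x)=\liminf_{|y|\to\infty}\big(\xi_s\cdot y+d(y,x)\big).
\]
This function is dominated and Borel in $s$. By \eqref{eq:stable}, the difference $u_s(x)-\xi_s\cdot x$ is bounded, uniformly in $s$. It is also $\Z^2$-periodic in $x$.

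We claim that $(u_s)$ is a fan on $\R^2$. Choose $y_m\to\infty$ realizing the lower limit at $x$. A subsequence of minimizing geodesics from $y_m$ to $x$ converges to a backward ray $z\colon(-\infty,0]\to\R^2$. This ray satisfies $u_s(z(-t))\leq u_s(x)-t$, so it is calibrated. Thus $A_s(x)\neq\emptyset$. Along any calibrated backward ray,
\[
t=\xi_s\cdot\big(x-z(-t)\big)+O(1)=\|x-z(-t)\|+O(1).
\]
Hence $z(-t)$ tends to infinity in the direction $s$, and the claim follows.

By Lemma \ref{lem:rkc}, $\xi=P[s\mapsto\xi_s](\zeta)$ defines a diffeomorphism $\D\to K^*$. In this coordinate the function of Proposition \ref{prop:fan} has the form
\[
U=\xi\cdot x+w(x,\xi),
\]
where $w$ is periodic in $x$. Put $B=\lambda\overline{K^*}$. As in Remark \ref{rem:smooth}, we mollify $w$ on $\T^2$ and consider the two maps
\[
E(x,\xi)=(x,\ \xi+\partial_xw),\qquad G(x,\xi)=(x+\partial_\xi w,\ \xi)
\]
on $\T^2\times B$. The map $E$ is an embedding into $D^*_F\T^2$. For each $\xi$, the map $x\mapsto x+\partial_\xi w$ is a local diffeomorphism of $\T^2$, because its derivative is the mixed Hessian. It is homotopic to the identity, so it is a diffeomorphism. Therefore $G$ is a diffeomorphism of $\T^2\times B$. Finally,
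\[
E^*(p\,\dd q)-G^*(p\,\dd q)=\dd\big(w-\xi\cdot\partial_\xi w\big).
\]
So $E\circ G^{-1}$ is a symplectic embedding, and part 1 is proved.

\begin{Remark}
Suppose that $F$ is invariant under the glide reflection $(x_1,x_2)\mapsto(x_1+\frac12,-x_2)$. If we mollify with a radial kernel, the whole construction is equivariant. Hence part 1 also holds for Klein bottles.
\end{Remark}

\subsection{The projective plane}\label{sec:rp}
We rescale so that $\sys(F)=\pi$ and lift $F$ to $S^2$. Let $\alpha$ be the antipodal map. The round metric $g$ now has curvature one, and we write $|p|$ for dual Riemannian norms. We shall construct an $\alpha$-equivariant embedding $\lambda D^*_gS^2\to D^*_FS^2$.

Fix $\mu\in(0,1)$ and $\delta>0$ with $\sqrt\delta<1-\mu$. A third parameter $\eta\in(0,\delta/6)$ will be taken sufficiently small. For $t,t'\in\R/2\pi\Z$, we write $|t-t'|$ for their distance on this circle.

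\subsubsection*{Step 1: a flat collar}
A shortest non-contractible loop lifts to a unit speed closed geodesic $\gamma\colon\R/2\pi\Z\to S^2$ with $\gamma(t+\pi)=\alpha(\gamma(t))$. Each arc of $\gamma$ of length $\pi$ joins antipodal points and is therefore minimizing. By reversibility,
\begin{equation}\label{eq:isom}
d_F(\gamma(t),\gamma(t'))=|t-t'| .
\end{equation}
So $\gamma$ is embedded, and $\alpha$ exchanges the two discs that it bounds.

Choose coordinates $(t,n)$ near $\gamma=\{n=0\}$ such that $\alpha(t,n)=(t+\pi,-n)$ and $\dd t=p(\dot\gamma)$ along $\gamma$. We write $\{n\geq n_1\}$ for the whole closed disc on the positive side of the circle $\{n=n_1\}$. Along $\gamma$ we have $|\dd t|\leq F$. After rescaling $n$, we also have $|\dd n|\leq\sqrt{1-\mu}\,F$ there. Since $2-\mu<\mu^{-2}$, there is $n_0>0$ with
\[
F_{\mathrm{flat}}:=\sqrt{\dd t^2+\dd n^2}\leq F/\mu\qquad\text{on }\{|n|\leq n_0\}.
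\]
Assume $4\eta<n_0$. Let $\chi(n)\in[0,1]$ be a smooth function equal to $1$ for $|n|\leq\eta$ and to $0$ for $|n|\geq2\eta$. Then
\[
F_1=\chi F_{\mathrm{flat}}+(1-\chi)F/\mu
\]
is a Finsler metric on $S^2$ with $F_1\leq F/\mu$. It satisfies $F_1\geq F_{\mathrm{flat}}$ on $\{|n|\leq n_0\}$. For small $\eta$ it has the following property.
\begin{equation}\label{eq:short}
\text{Every path in $\{n\geq\eta\}$ from $(t,\eta)$ to $(t',\eta)$ has length at least $|t-t'|$.}
\end{equation}
To see this, consider the finitely many excursions of the path beyond $n=2\eta$ that reach $n=n_0$. The $F$-length $l$ of such an excursion is at least $\mu n_0$. By \eqref{eq:isom}, the $t$-coordinates of its endpoints are at distance at most $l+O(\eta)$. For small $\eta$ this is at most $l/\mu$, which is the $F_1$-length of the excursion. The remaining pieces of the path lie in the region where $F_1\geq|\dd t|$. This proves \eqref{eq:short}.

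Let $D_1$ be the closed disc $\{n\geq-\eta\}$ with the metric $F_1$.

\subsubsection*{Step 2: a model disc}
Choose a smooth function $\nu$ on $[-\eta,\frac\pi2+2\eta]$ with $0\leq\nu'\leq1$, such that $\nu(n)=0$ for $n\leq\eta$ and $\nu(n)=n-2\eta$ for $n\geq3\eta$. Let $D_0$ be the disc with the Riemannian metric
\[
\dd n^2+\cos^2\nu(n)\,\dd t^2 .
\]
The map $\Pi(t,n)=(t,\nu(n))$ sends $D_0$ to the closed round hemisphere, written in longitude and latitude. It is $1$-Lipschitz, and it is an isometry on $\{n\geq3\eta\}$. Hence $D_0$ also satisfies \eqref{eq:short}. We identify the flat bands $\{|n|\leq\eta\}$ of $D_0$ and $D_1$.

For $i=0,1$, let $u^i_s$ be the distance in $D_i$ from the boundary point $(s,-\eta)$. Near the boundary, minimizing paths are straight lines. So a minimizing path from $(s,-\eta)$ to an interior point meets the boundary only at its starting point. This shows that $A_s(x)\neq\emptyset$. Conversely, a calibrated maximal backward geodesic has finite length and converges to a boundary point. It is the final part of a minimizing path from $(s,-\eta)$, so that boundary point is $(s,-\eta)$. Thus $(u^i_s)$ is a fan in the interior of $D_i$.

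Let $U_i$, $C_i(x)$ and $M_i$ be the objects given by Proposition \ref{prop:fan} and Remark \ref{rem:smooth}. By \eqref{eq:short}, on the flat band we have
\begin{equation}\label{eq:band}
u^0_s(t,n)=u^1_s(t,n)=\sqrt{|t-s|^2+(n+\eta)^2}.
\end{equation}
In particular $U_0=U_1$ for $|n|<\eta$. These functions are smooth there, as one sees by substituting $t-s$ for $s$ in the Poisson integral.

We need two facts about the size of $M_0$. Let $\rho_s$ be the round distance from the point of longitude $s$ on the equator. Then
\begin{equation}\label{eq:round}
\rho_s\circ\Pi\leq u^0_s\leq\rho_s\circ\Pi+6\eta .
\end{equation}
The first inequality holds because $\Pi$ is $1$-Lipschitz. For the second, transport a round minimizing path by the $1$-Lipschitz map $(t,\vartheta)\mapsto(t,\vartheta+2\eta)$, and add two meridian segments of length at most $3\eta$. For small $\eta$ we claim the following.
\begin{itemize}
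\item[(A)] If $\nu(x)\geq\delta$, then $C_0(x)\supset\{|p|\leq\mu\}$.
\item[(B)] If $x$ has $n\geq0$ and $\nu(x)\leq\delta$, then $C_0(x)$ contains a segment $\{|p_t|\leq\mu^2,\ p_n=\beta\}$ for some $\beta\in\R$.
\end{itemize}

For (A), let $v\in A_s(x)$, and let $y$ be the point at distance $\delta/2$ behind $x$ on the geodesic with velocity $v$. This segment lies in the round part of $D_0$. By \eqref{eq:round},
\[
\rho_s(\Pi x)\geq\rho_s(\Pi y)+\delta/2-6\eta .
\]
The round minimizing geodesic from a point of the equator to $\Pi x$ is unique. So, by compactness, $v$ converges to the final velocity of this geodesic as $\eta\to0$, uniformly in $s$ and $x$. As $s$ varies, these velocities fill the unit circle. Now (A) follows from part 3 of Proposition \ref{prop:fan}.

For (B), let $x=(t,n)$. Rotational symmetry and \eqref{eq:round} give
\[
\int_{t-\pi}^{t}\partial_tu^0_s(x)\,\dd s=u^0_{t-\pi}(x)-u^0_t(x)\geq\pi-2\delta-6\eta>\pi\mu^2 .
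\]
Hence the closure of $C_0(x)$ contains a covector with $p_t>\mu^2$. The set $C_0(x)$ is open, convex and symmetric under $p_t\mapsto-p_t$. This gives (B).

We now fix $\eta$ so small that \eqref{eq:short}, (A) and (B) hold.

\subsubsection*{Step 3: comparison of the two discs}
Let $Y_i=\{n\geq0\}\subset D_i$, and let $\mathcal A\subset M_0$ be a compact set lying over $Y_0$. We claim that there is a symplectic embedding
\[
\Psi\colon\mathcal A\to\{F_1^*<1\}\cap T^*Y_1
\]
which is the identity near $\{n=0\}$ and maps the part over $\{n>0\}$ into the part over $\{n>0\}$.

Choose $r$ and smooth approximations of $U_0$ and $U_1$ as in Remark \ref{rem:smooth}, leaving both functions unchanged for $0\leq n\leq\eta/2$. On $Y_i\times\D_r$, define
\[
E_i(x,\zeta)=(x,\dd_xU_i)\in T^*Y_i,\qquad G_i(x,\zeta)=(\zeta,-\dd_\zeta U_i)\in T^*\D .
\]
The pull-backs of the canonical one-forms under $E_i$ and $G_i$ differ by $\dd U_i$. Hence $E_i^*\omega_{\mathrm{can}}=G_i^*\omega_{\mathrm{can}}$. The maps $E_i$ are embeddings.

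Fix $\zeta$. The map $x\mapsto\dd_\zeta U_i(x,\zeta)$ is a local diffeomorphism, since the mixed Hessian is invertible. We show that it is injective on the circle $\{n=0\}$. Let $e$ be the $2\pi$-periodic function equal to $\sqrt{\tau^2+\eta^2}$ on $[-\pi,\pi]$. For $0<a\leq\pi$, the function
\[
\tau\mapsto e(\tau+a)-e(\tau)
\]
has positive derivative on $(-\pi,\pi-a)$, by convexity of $e$. It has negative derivative on $(\pi-a,\pi)$, where $e'(\tau+a)<0<e'(\tau)$. So it is unimodal and non-constant. By \eqref{eq:band} and part 1 of Lemma \ref{lem:rkc}, the function $U_i(x,\cdot)-U_i(x',\cdot)$ has no critical point when $x\neq x'$ lie on $\{n=0\}$. This is the required injectivity.

By degree theory, a local diffeomorphism from a closed disc to the plane that is injective on the boundary is a diffeomorphism onto the closed Jordan domain bounded by the boundary curve. Here the boundary curve is the same for $i=0$ and $i=1$. Hence $G_0$ and $G_1$ are embeddings with the same image. The map
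\[
\Psi=E_1\circ G_1^{-1}\circ G_0\circ E_0^{-1}
\]
has all the claimed properties.

\subsubsection*{Step 4: crossing the equator}
Put $n_\delta=\delta+2\eta$, so that $\nu(n_\delta)=\delta$. The pairs $(n,\beta)$ for which the segment in (B) lies in $C_0(x)$ form an open set. Its slices over $n\in[0,n_\delta]$ are non-empty intervals. By (A) and $\cos\delta>\mu$, it contains $(n_\delta,0)$.

So we can choose $\beta=\beta(n)$ smoothly, constant near $0$ and equal to zero near $n_\delta$. We extend $\beta$ by zero for $n\geq n_\delta$. Since $M_0\subset\{|p|<1\}$, we have $|\beta|\leq\sqrt{1-\mu^4}$. By compactness, there is $b>0$ with
\begin{equation}\label{eq:neck}
\{0\leq n\leq n_\delta,\ |p_t|\leq\mu^2,\ |p_n-\beta(n)|\leq b\}\subset M_0 .
\end{equation}

Choose a diffeomorphism $h\colon[0,\frac\pi2]\to[0,\frac\pi2+2\eta]$ with the following properties:
\begin{itemize}
\item $h$ is linear near $0$, and $h(\vartheta)=\vartheta+2\eta$ for $\vartheta\geq\sqrt\delta$;
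\item $h'\geq1/b$ wherever $h\leq n_\delta$, and $h'\geq\mu$ everywhere.
\end{itemize}
Such a map exists. Indeed, $h$ can rise to $n_\delta$ on an arbitrarily short interval, and the mean slope needed afterwards is then close to $1-\sqrt\delta>\mu$.

We have $\cos\sqrt\delta>\mu$. So the diffeomorphism $(t,\vartheta)\mapsto(t,h(\vartheta))$ from the closed round hemisphere to $Y_0$ multiplies lengths by at least $\mu$. Let $X$ be the set $\{|p|\leq\mu^2\}$ over this hemisphere. The cotangent lift maps $X$ into $\{|p|\leq\mu\}$. Over $\{n\leq n_\delta\}$, the image also satisfies $|p_t|\leq\mu^2$ and $|p_n|\leq b$. We compose the lift with translation by the closed form $\beta(n)\,\dd n$. By (A) and \eqref{eq:neck}, the image of $X$ is then a compact set $\mathcal A\subset M_0$.

Next we apply the map $\Psi$ of Step 3. Finally, we translate by the closed form $-\beta(0)\chi_1(n)\,\dd n$, where $\chi_1\in[0,1]$ equals $1$ near $0$ and is supported in $[0,\eta)$. The last translation changes $F_1^*$ by at most $\sqrt{1-\mu^4}$. Since $F_1^*\geq\mu F^*$, we obtain a symplectic embedding
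\[
X\to\{F^*<\kappa\}\cap T^*Y_1,\qquad \kappa=\frac{1+\sqrt{1-\mu^4}}{\mu}.
\]

Near the equator the two translations cancel. So the embedding is there the cotangent lift of $(t,\vartheta)\mapsto(t,h'(0)\vartheta)$, which commutes with $\alpha$. We may therefore extend it equivariantly over the other hemisphere. The two open hemispheres are mapped over different sides of $\gamma$, so the extension is an embedding of $\{|p|\leq\mu^2\}\subset T^*S^2$.

Conjugating by a fibre dilation gives an equivariant symplectic embedding
\[
(\mu^2/\kappa)\,D^*_gS^2\hookrightarrow D^*_FS^2 .
\]
It descends to $\RP^2$. Since $\mu^2/\kappa\to1$ as $\mu\to1$, part 2 is proved.\qed

\section{Proof of Theorem \ref{thm:cap}}
Put $\sigma=\sys(F)$.

\subsection{Upper bound}
We argue as in \cite{BBZ}. Choose coordinates on $\T^2$ in which the fibres are the circles $\{q_2=\mathrm{const}\}$, each parametrized by $q_1\in\R/\Z$ with constant speed. By reversibility, $|p_1|<L$ on $D^*_F\T^2$, and $p_2$ is bounded there. An open annulus of area $2L$ embeds symplectically into the disc of area $2L$, and every bounded annulus embeds into $\C$. Hence $D^*_F\T^2$ embeds into $Z(2L)$.

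\subsection{Lower bound}
\subsubsection*{The torus}
Let $K$ be the open unit ball of the stable norm, which is symmetric. By \eqref{eq:stable}, $\|k\|\geq\sigma$ for all $k\in\Z^2\setminus\{0\}$. So $\frac\sigma2K$ projects injectively to $\T^2$. By Theorem \ref{thm:emb},
\[
c(D^*_F\T^2)\geq c\big(\tfrac\sigma2K\times\lambda K^*\big)=\tfrac{\lambda\sigma}{2}\,c(K\times K^*).
\]
The main theorem of \cite{OAI} states that $c_G(K\times K^*)=4$ for the interior $K$ of every origin-symmetric convex body in $\R^n$, $n\geq2$. Letting $\lambda\to1$ gives $c(D^*_F\T^2)\geq2\sigma$.

\begin{Remark}
This is the only use of \cite{OAI} in our proofs. For capacities that dominate the Hofer--Zehnder capacity, it can be replaced by the equality $c_{\mathrm{HZ}}(K\times K^*)=4$ of \cite[Theorem 1.7]{AKO}.
\end{Remark}

\subsubsection*{The projective plane}
For the metric of curvature one on $\RP^2$, the unit disc cotangent bundle has Gromov width $2\pi$, which is twice the systole \cite{FR}. By scaling and Theorem \ref{thm:emb}, $c(D^*_F\RP^2)\geq2\lambda\sigma$ for all $\lambda<1$.\qed

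\section{Proof of Theorem \ref{thm:vit}}
Let $W\subset\HH$ be an invariant convex body. For every $\varepsilon>0$ there is an invariant convex body $W'$, with smooth and positively curved boundary, such that $W'\subset W\subset(1+\varepsilon)W'$. So we may assume that $W$ itself has such a boundary.

We recall the Finsler metric associated with $W$, compare \cite{CT}. Regard $T^*S^2$ as the set of pairs $(q,p)$ of imaginary quaternions with $|q|=1$ and $\langle q,p\rangle=0$. The map
\[
\Phi\colon\HH\setminus\{0\}\to T^*S^2\setminus S^2,\qquad \Phi(x)=\Big(\frac{\bar xjx}{|x|^2},\ -\frac14\,\bar xkx\Big),
\]
is a double cover with deck transformation $x\mapsto-x$. Evaluating on the vectors $x,ix,jx,kx$ shows that
\[
\Phi^*\langle p,\dd q\rangle=\tfrac12\langle ix,\dd x\rangle .
\]
Thus $\Phi$ is symplectic and preserves actions. Since $|p|=|x|^2/4$, the punctured ball $B(4\pi r)\setminus\{0\}$ is the preimage of $\{0<|p|<r\}$.

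The preimages of the cotangent fibres are the punctured planes $(\R+\R j)x$. On each of them, $\Phi$ is the complex squaring map followed by a linear isomorphism. A positively curved symmetric oval with polar equation $r=1/f(\theta)$ satisfies $f+f''>0$. Its square has polar equation $r=1/\tilde f(\theta)$, where $\tilde f(\theta)=f(\theta/2)^2$, and
\[
\tilde f+\tilde f''=f^2+\tfrac12\big(ff''+(f')^2\big)>0 .
\]
So the square is again positively curved. Consequently $\Phi(\partial W)=\partial D^*_FS^2$ for a Finsler metric $F$ on $S^2$.

Under $\Phi$, left multiplication by $j$ becomes $(q,p)\mapsto(q,-p)$. Left multiplication by $i$ becomes the cotangent lift of the antipodal map. Hence $F$ is reversible and descends to $\RP^2$. Let $\sigma$ be its systole on $\RP^2$. It suffices to prove that
\[
c_Z(W)\leq4\sigma\leq c_G(W).
\]

\subsection{Upper bound}
A shortest non-contractible loop in $\RP^2$ gives a closed geodesic of length $2\sigma$ on $S^2$. Its lift to $\partial W$ is a closed characteristic of action at most $4\sigma$. Abbondandolo, Edtmair and Kang \cite{AEK}, building on \cite{Edt}, proved that the cylindrical capacity of a convex body in $\R^4$ equals the minimal action of a closed characteristic on its boundary. Hence $c_Z(W)\leq4\sigma$.

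\subsection{Lower bound}
Let $\lambda<1$ and $r=\lambda\sigma/\pi$. Section \ref{sec:rp} provides a symplectic embedding
\[
\Theta\colon\{|p|<r\}\to D^*_FS^2 .
\]
It need not preserve the zero section, so we cannot lift it directly through $\Phi$.

The Lagrangian sphere $\Lambda=\Theta(S^2)$ has self-intersection number $-2$, and therefore generates $H_2(T^*S^2;\Z)$. The homology sequence of the pair $(T^*S^2,T^*S^2\setminus\Lambda)$ shows that $H_1(T^*S^2\setminus\Lambda;\Z)=\Z/2$, generated by a meridian of $\Lambda$. The boundary of a large disc in a cotangent fibre also represents the generator, since this disc has intersection number $\pm1$ with $\Lambda$.

Let $N$ be the corresponding double cover of $T^*S^2\setminus\Lambda$, with the pulled-back symplectic form. It is non-trivial over $T^*S^2\setminus\overline{D^*_FS^2}$ and over $\Theta(\{0<|p|<r\})$. Both sets have fundamental group $\Z/2$. So, by means of $\Phi$ and $\Theta$, their preimages in $N$ are symplectomorphic to $\HH\setminus W$ and to $B(4\pi r)\setminus\{0\}$.

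Adding the centre of this ball to $N$ gives a connected symplectic four-manifold $\widehat N$. The complement $\widehat W$ of $\HH\setminus W$ in $\widehat N$ is compact and contains $B(4\pi r)$. The symplectic form of $\widehat N$ is exact, because it is exact on $N$ and on the ball, and the intersection of these two sets is simply connected. In particular $\widehat N$ contains no symplectic spheres.

We now apply the theorem of Gromov and McDuff \cite[Theorem 9.4.2]{MS}. It concerns a connected symplectic four-manifold without embedded symplectic spheres of self-intersection $-1$, in which the complement of a compact set is identified symplectically with the complement of a compact star-shaped set in $\R^4$. It states that such a manifold is symplectomorphic to $\R^4$, by a map that agrees with the given identification outside any prescribed neighbourhood of the compact set.

Hence $\widehat W$ embeds symplectically into the interior of $(1+\varepsilon)W$ for every $\varepsilon>0$. It follows that $c_G(W)\geq4\pi r=4\lambda\sigma$. Letting $\lambda\to1$ completes the proof.\qed

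\begin{thebibliography}{99}

\bibitem{AEK} A.~Abbondandolo, O.~Edtmair, and J.~Kang. On closed characteristics of minimal action on a convex domain. arXiv:2412.01777, 2024.

\bibitem{AZ} M.-C.~Arnaud and M.~Zavidovique. Weak K.A.M.\ solutions and minimizing orbits of twist maps. \emph{Trans. Amer. Math. Soc.}, 376, 2023.

\bibitem{AKO} S.~Artstein-Avidan, R.~Karasev, and Y.~Ostrover. From symplectic measurements to the Mahler conjecture. \emph{Duke Math. J.}, 163, 2014.

\bibitem{Ban} V.~Bangert. Geodesic rays, Busemann functions and monotone twist maps. \emph{Calc. Var. Partial Differential Equations}, 2, 1994.

\bibitem{BBZ} G.~Benedetti, J.~Bimmermann, and K.~Zehmisch. Symplectic capacities of disc cotangent bundles of flat tori. arXiv preprint, 2023.

\bibitem{BCG} G.~Besson, G.~Courtois, and S.~Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. \emph{Geom. Funct. Anal.}, 5, 1995.

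\bibitem{BI} D.~Burago and S.~Ivanov. On asymptotic volume of Finsler tori, minimal surfaces in normed spaces, and symplectic filling volume. \emph{Ann. of Math.}, 156, 2002.

\bibitem{CT} J.~Chaidez and S.~Tanny. The Pu inequality and the Viterbo conjecture with finite symmetry. arXiv:2610.31906, 2026.

\bibitem{Dur} P.~Duren. \emph{Harmonic Mappings in the Plane}. Cambridge University Press, 2004.

\bibitem{Edt} O.~Edtmair. Disk-like surfaces of section and symplectic capacities. \emph{Geom. Funct. Anal.}, 34, 2024.

\bibitem{FR} B.~Ferreira and V.~G.~B.~Ramos. Symplectic embeddings into disk cotangent bundles. \emph{J. Fixed Point Theory Appl.}, 24, 2022.

\bibitem{FRV} B.~Ferreira, V.~G.~B.~Ramos, and A.~Vicente. Gromov width of the disk cotangent bundle of spheres of revolution. arXiv preprint, 2023.

\bibitem{Gromov} M.~Gromov. Pseudo holomorphic curves in symplectic manifolds. \emph{Invent. Math.}, 82, 1985.

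\bibitem{GHR} J.~Gutt, M.~Hutchings, and V.~G.~B.~Ramos. Examples around the strong Viterbo conjecture. \emph{J. Fixed Point Theory Appl.}, 24, 2022.

\bibitem{HO} P.~Haim-Kislev and Y.~Ostrover. A counterexample to Viterbo's conjecture. arXiv:2405.16513, 2024.

\bibitem{Hed} G.~A.~Hedlund. Geodesics on a two-dimensional Riemannian manifold with periodic coefficients. \emph{Ann. of Math.}, 33, 1932.

\bibitem{Iv} S.~Ivanov. Filling minimality of Finslerian 2-discs. \emph{Proc. Steklov Inst. Math.}, 273, 2011.

\bibitem{MS} D.~McDuff and D.~Salamon. \emph{$J$-holomorphic Curves and Symplectic Topology}. American Mathematical Society, second edition, 2012.

\bibitem{MRV} A.~Melo, V.~G.~B.~Ramos, and A.~Vicente. Symplectic capacities of $S^1$-invariant dynamically convex domains in $\R^4$. arXiv:2606.02452, 2026.

\bibitem{OAI} OpenAI. Symplectic balls in symmetric polar products. Preprint, \texttt{github.com/openai/math}, September 2026.

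\bibitem{Pu} P.~M.~Pu. Some inequalities in certain nonorientable Riemannian manifolds. \emph{Pacific J. Math.}, 2, 1952.

\bibitem{Sab} S.~Sabourau. Local extremality of the Calabi--Croke sphere for the length of the shortest closed geodesic. \emph{J. Lond. Math. Soc.}, 82, 2010.

\bibitem{ZZ} J.~Zhang and A.~Zhu. Geometry and dynamics on Liouville domains in $T^*\T^2$. arXiv:2603.29253, 2026.

\end{thebibliography}

\end{document}
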